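\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,array}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\Ad}{{\mathrm{Ad}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}

\begin{document}

\title{Global uniqueness of unipotent representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the everywhere spherical unipotent representations of a split adjoint simple group over a number field, attached to distinguished nilpotent orbits of the dual group, have multiplicity one in the space of all automorphic forms. One orbit, $E_8(a_7)$, is left open. The main point is that these representations are never cuspidal.
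\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field with ring of ad\`eles $\bbA$, and let $G$ be a split, adjoint, simple group over $k$. Let $\calO^\vee$ be a distinguished nilpotent orbit in the Lie algebra of the dual group, and let $\lambda$ be one half of its neutral element. For every place $v$ let $\pi_v$ be the irreducible spherical representation of $G(k_v)$ with parameter $\lambda$. Thus the Satake parameter at a finite place is $q_v^{\lambda}$. The unipotent representations studied here are the products $\pi=\otimes_v\pi_v$. Put
\[
m(\pi)=\dim\Hom_{G(\bbA)}(\pi,\mathcal A),
\]
where $\mathcal A$ is the space of automorphic forms. Arthur's conjectures \cite{Ar1} predict that $m(\pi)=1$.

If $\calO^\vee$ is regular then $\pi$ is trivial. If $\calO^\vee$ is subregular and $G$ has type $D$ or $E$, then $\pi$ is the minimal representation. Its uniqueness was conjectured in \cite{MS}, and Kobayashi and Savin \cite{KS} proved multiplicity one for minimal and other small representations of groups attached to Jordan algebras. Further down the list of distinguished orbits $\pi$ ceases to be small, and their argument no longer applies.

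The existence of an automorphic realization of $\pi$ is known, by work of Moeglin \cite{Mo1} and Miller \cite{Mi} among others; see also \cite{He}. Kazhdan and Okounkov \cite{KO}, and De Martino, Heiermann and Opdam \cite{DHO}, showed that $\pi$ occurs exactly once among residues of Borel Eisenstein series. These results say nothing about cusp forms, and cusp forms with the same Hecke eigenvalues at almost all places can exist. The full multiplicity is known for $G_2$ by Gan \cite{Ga}, and for symplectic and orthogonal groups it falls under the work of Moeglin \cite{Mo2} and Arthur \cite{Ar2}. For minimal and next-to-minimal representations see also \cite{G2}, and for function fields see \cite{UAR}. Our main result is the following.

\begin{thm}\label{T:main}
Let $G$ be a split, adjoint, simple group over a number field, and let $\calO^\vee$ be a distinguished orbit other than $E_8(a_7)$. Then $\pi$ does not occur in the space of cusp forms, and $m(\pi)=1$.
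\end{thm}

For $E_8(a_7)$ we prove only that $\pi$ occurs exactly once in the orthogonal complement of the cusp forms.

The proof has two parts. If $G$ is not of type $G_2$, $F_4$ or $E_8$, it is the adjoint quotient of a Levi subgroup of a larger group. A cuspidal realization of $\pi$ would give an Eisenstein series on that group whose constant term is a product of Dedekind zeta functions. The completed zeta function has residues of opposite signs at $0$ and $1$, and this contradicts the Maass--Selberg relations. The same argument, applied to Levi subgroups, determines the non-cuspidal multiplicity for every $G$. Passing to Eisenstein series on a larger group is an idea used by Moeglin \cite{Mo2}, and the positivity of their residues was exploited by Lapid and Rallis \cite{LR}.

For $F_4$ and $E_8$ there is no larger group. By \cite{GGS2} and \cite{G1}, a cusp form has a non-zero Fourier coefficient attached to a nilpotent element with anisotropic centralizer. We determine the possible elements and exclude them. Those that are anisotropic because of a real place are excluded by a version, with signs, of the rank argument of \cite{Ho} and \cite{KS}. Those coming from division algebras are excluded at a $p$-adic place. What is left is the orbit $F_4(a_3)$. There a cusp form would descend to a cuspidal theta function on the double cover of $\SL_2$ that is even at every place, and there is no such function.

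Section \ref{S:unip} recalls the known properties of $\pi$. Sections \ref{S:eis} and \ref{S:noncusp} contain the first part of the proof. Section \ref{S:fourier} reviews Fourier coefficients, and Section \ref{S:hasse} lists the anisotropic centralizers. Sections \ref{S:real} and \ref{S:padic} deal with real and $p$-adic places. The proof is completed in Section \ref{S:global}.

\section{Unipotent representations}\label{S:unip}

Fix a Borel subgroup $B$ with split torus $T$, and the standard maximal compact subgroup $K=\prod K_v$. Let $W$ be the Weyl group. For $\mu\in X^*(T)\otimes\bbR$ let $I_v(\mu)$ be the normalized principal series induced from $|\cdot|_v^\mu$. Its spherical constituent is said to have \emph{parameter} $\mu$. We call $\mu$ \emph{integral} if it takes integer values on coroots. We number simple roots as in Bourbaki, and often write $\mu$ as the list of its values on simple coroots. The fundamental weights are $\varpi_i$.

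We take $\lambda$ dominant. It is integral, since distinguished orbits are even. Let $\calO\subset\g$ be the Barbasch--Vogan dual of $\calO^\vee$. We use \cite{Ca} for tables of orbits and of unipotent characters. At archimedean places we work with smooth vectors and continuous functionals. The following facts are known.

\begin{enumerate}
\item[(U1)] $\pi_v$ is the submodule of $I_v(-\lambda)$ generated by the spherical vector.
\item[(U2)] For $v$ finite, the Iwahori--Matsumoto involution takes $\pi_v$ to a discrete series representation. The Iwahori-fixed vectors of $\pi_v$, as a module for the finite Hecke algebra, correspond to the $W$-module $H^*(\mathcal B_e)^{A(e)}$. Here $e\in\calO^\vee$, $\mathcal B_e$ is its Springer fiber and $A(e)$ its component group. See \cite{KL}, \cite{BM1}.
\item[(U3)] For almost all $v$, the geometric wave front set of $\pi_v$ is the closure of $\calO$. See \cite{Ok}.
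\end{enumerate}

\begin{thm}[\cite{KO}, \cite{DHO}]\label{T:KO}
The representation $\pi$ occurs exactly once in the part of $L^2(G(k)\backslash G(\bbA))$ whose cuspidal support is the trivial character of $T$.
\end{thm}

\begin{lemma}\label{L:L2}
Every automorphic realization of $\pi$ is square integrable.
\end{lemma}
\begin{proof}
Fix a finite place $v$. By (U2) and Casselman's criterion, the exponents of $\pi_v$ along $B$ are combinations of the simple roots with strictly negative coefficients. A constant term factors through a Jacquet module of $\pi_v$, so its exponents are restrictions of these. Now apply Langlands' criterion \cite[I.4.11]{MW2}.
\end{proof}

\section{Residues of Eisenstein series}\label{S:eis}

Let $H$ and $G'$ be split adjoint groups as in the following table.
\[
\begin{array}{c||c|c|c|c|c}
H & B_n\ (n\ge2) & C_n\ (n\ge 2) & D_n\ (n\ge4) & E_6 & E_7\\ \hline
G' & B_{n+1} & C_{n+1} & D_{n+1} & E_7 & E_8\\ \hline
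\dim r & 2n & 2n+1 & 2n & 27 & 56\\ \hline
\epsilon & 1 & 0 & 0 & 0 & 1
\end{array}
\]
The group $G'$ has a self-associate maximal parabolic subgroup whose Levi factor $M'$ is an extension of $H$ by a split central torus. The dual group of $H$ acts on the dual nilradical by the sum of an irreducible representation $r$ and $\epsilon$ copies of the trivial one.

\begin{prop}\label{P:eis}
Let $\sigma=\otimes\sigma_v$ be a representation of $H(\bbA)$ such that every $\sigma_v$ is spherical with a real integral parameter $\mu_v$. Let $X_v$ be the multiset of eigenvalues of $\mu_v$ on $r$. Assume that $X_v=X$ for all finite $v$, where $X=-X$. Then $\sigma$ is not cuspidal.
\end{prop}
\begin{proof}
Suppose that $\varphi$ is a spherical cusp form generating $\sigma$. Pull it back to $M'$, and twist it by an everywhere unramified unitary Hecke character, composed with a rational character of $M'$. Let $M(s)$ be the intertwining operator in the constant term of the resulting spherical Eisenstein series on $G'$. By \cite{La}, $M(s)\varphi=c(s,\chi)\varphi^w$, where $\varphi^w$ is a Weyl conjugate of $\varphi$, independent of $s$. Up to a positive constant,
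\[
c(s,\chi)=\left(\frac{L(2s,\chi^2)}{L(2s+1,\chi^2)}\right)^{\epsilon}\prod_v\prod_{m\in X_v}\frac{L_v(s-m,\chi_v)}{L_v(s-m+1,\chi_v)} .
\]
Here $\chi$ is a fixed power of the twisting character, and the $L$-functions are complete.

We first show that $X_v=X$ at archimedean places too. Write $\chi_v=|\cdot|_v^{it_v}$ there. By the unit theorem we can choose $\chi$ so that the numbers $t_v$ are distinct. Consider the identity $M(-s)M(s)=1$. By Hecke's functional equation, the scalar identity that it expresses also holds if every $X_v$ is replaced by $X$. Dividing one by the other gives
\[
\prod_{v\mid\infty}\ \frac{\prod_{m\in X_v}p_v(s+it_v-m)}{\prod_{m\in X}p_v(s+it_v-m)}=1,
\]
where $p_v(z)=z^{-1}\cot(\pi z/2)$ for real $v$ and $p_v(z)=z^{-2}$ for complex $v$. The zeros and poles of the factor indexed by $v$ lie on the line $\mathrm{Im}(s)=-t_v$, so each factor has divisor zero. The cotangents contribute a periodic divisor and the powers of $z$ a finite one. Both must vanish, hence $X_v=X$.

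Now take $\chi=1$. Let $\xi$ be the completed zeta function of $k$, and let $n(j)$ be the multiplicity of $j$ in $X$. Let $m$ be the largest element of $X$. Then $X\subset m+\bbZ$, and
\[
c(s)=\left(\frac{\xi(2s)}{\xi(2s+1)}\right)^{\epsilon}\prod_{j\in m+\bbZ,\ j\le m}\xi(s-j)^{n(j)-n(j+1)} .
\]
Since $\varphi$ is cuspidal, the poles of $M(s)$ in $\mathrm{Re}(s)>0$ are real and simple \cite[IV.3]{MW2}. At such a pole, by the Maass--Selberg relations, the squared norm of the residue of the Eisenstein series is a positive multiple of $\mathrm{Res}\,c(s)\cdot(\varphi^w,\varphi)$. Therefore \emph{all residues of $c(s)$ in $s>0$ have the same sign.}

At $s=m+1$ there is a pole of order $n(m)$. Hence $n(m)=1$, and the residue is positive. As $X=-X$ has more than one element, $m>0$.

Next, $n(m-1)\ge1$. For $m=1/2$ this follows from $X=-X$. If $m\geq1$ and $n(m-1)=0$, then $\xi(s-m+1)$ occurs in the denominator. A non-real zero $z$ of $\xi$ with $\mathrm{Re}(z)\geq 1/2$ gives a pole at $s=z+m-1$, where no other factor vanishes. This is impossible.

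Finally, at $s=m$ the factor $\xi(s-m)$ has a simple pole with negative residue. Every other factor is either positive there or has a pole. So $c(s)$ has a multiple pole or a negative residue at $m$, a contradiction.
\end{proof}

\section{Cuspidal support}\label{S:noncusp}

We need one consequence of the classification of the spherical unitary dual of split $p$-adic groups, see \cite{Ba}, \cite{BC}.

\begin{lemma}\label{L:unitary}
Let $H$ be as in Section \ref{S:eis}, of rank at most $7$, and let $v$ be finite. A unitary spherical representation of $H(k_v)$ with a real integral parameter $\mu$ is determined by the length of $\mu$ and its class modulo the root lattice. Moreover $\mu$ is conjugate to $-\mu$.
\end{lemma}
\begin{proof}
By the classification, a real unitary parameter has the form $h'/2+\nu$. Here $h'$ is the neutral element of an $\mathfrak{sl}_2$-triple in the dual Lie algebra, $\nu$ is a dominant element in the derived algebra of the centralizer of the triple, and all simple roots of this centralizer are less than $1$ on $\nu$. Their values on $\nu$ are eigenvalues of $\ad(\mu)$, hence integers. So $\nu=0$, and $2\mu$ is the neutral element of an even orbit.

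It remains to see that the two invariants separate the even orbits. In $\mathfrak{so}_n$, $n\le14$, a partition with odd parts $d$ has $|\mu|^2=\sum(d^3-d)/24$. The parts $3,5,\dots,13$ contribute $1,5,14,30,55,91$, and the resulting sums are distinct. Partitions with even parts occur for $n=8,12$. They have half-integral $\mu$ and, for given $n$, distinct lengths. The two orbits with the same partition lie in different classes. In $\mathfrak{sp}_6$ the values of $4|\mu|^2$ are $0,3,8,11,35$. The Dynkin indices of the even orbits are
\begin{align*}
E_6:\quad&0,4,8,12,20,28,36,60,84,156;\\
E_7:\quad&\text{these, and }3,7,11,15,24,31,35,39,56,63,111,159,231,399.
\end{align*}
No value is repeated.
\end{proof}

\begin{thm}\label{T:noncusp}
For every distinguished $\calO^\vee$, the representation $\pi$ occurs exactly once in the orthogonal complement of the cusp forms. If $G$ is not of type $G_2$, $F_4$ or $E_8$, then $\pi$ is not cuspidal.
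\end{thm}
\begin{proof}
Decompose $L^2(G(k)\backslash G(\bbA))$ according to cuspidal support, and suppose that $\pi$ embeds in one summand. Then, for some standard Levi subgroup $M$, the spherical vector has a non-zero cuspidal constant term on $M$. This yields an irreducible cuspidal representation of $M(\bbA)$ which is spherical at every $v$, with a parameter $\lambda_v\in W\lambda$. Its central character is automorphic and positive, so it equals $|\cdot|^\nu$ for a real $\nu$. Thus
\[
\lambda_v=\mu_v+\nu,
\]
where $\mu_v$ lies in the span of the roots of $M$ and $\nu$ is independent of $v$. If $M=T$ we are in the situation of Theorem \ref{T:KO}. We show that $M\ne T$ is impossible, unless $M=G$ has type $G_2$, $F_4$ or $E_8$.

The center of $M$ is a split torus. Removing $\nu$, we obtain a cuspidal representation of each simple factor of the adjoint group of $M$, with integral parameters given by $\mu_v$.

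Suppose that one factor is $\PGL_n$. By the Jacquet--Shalika bound, the coordinates of its parameter at a finite place lie in $(-1/2,1/2)$. They differ by integers and have sum $0$, so they vanish. The standard $L$-function is then $\zeta_k(s)^n$, which is not entire. So there is no factor of type $A$. It follows that there is just one factor $H$, and that it occurs in the table of Section \ref{S:eis}.

We check the hypothesis of Proposition \ref{P:eis}. It is clear if $M=G$. If $G$ is classical, the coordinates of $\mu_v$ are obtained, up to order and signs, by deleting those of $\nu$ from those of $\lambda$. So $X_v$ is independent of $v$, and it is symmetric. If $G$ is exceptional and $M\neq G$, then $|\mu_v|^2=|\lambda|^2-|\nu|^2$ is independent of $v$. Also $\mu_v-\mu_{v'}=\lambda_v-\lambda_{v'}$ lies in the root lattice of $G$, hence in that of $M$. So Lemma \ref{L:unitary} applies. In all cases Proposition \ref{P:eis} gives a contradiction.
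\end{proof}

\section{Fourier coefficients}\label{S:fourier}

From now on $G$ has type $F_4$ or $E_8$. Let $\kappa$ be the Killing form and $\psi$ a non-trivial character of $\bbA/k$.

A \emph{Whittaker pair} $(S,x)$ in $\g$ consists of a semisimple $S$ with rational eigenvalues and an $x$ with $[S,x]=-2x$. Write $\g^S_j$ for the eigenspaces of $S$ and $\g_x$ for the centralizer of $x$. Let $N_{S,x}$ be the unipotent group with Lie algebra $\g^S_{>1}\oplus(\g^S_1\cap\g_x)$. It has the character $\psi_x(n)=\psi(\kappa(x,\log n))$. For a pair defined over $k$, let $\calF_{S,x}$ be the corresponding Fourier coefficient. When $S$ is the neutral element $h$ of an $\mathfrak{sl}_2$-triple containing $x$, we write $\calF_x$. Locally, an $(N_{h,x},\psi_x)$-equivariant functional is called an \emph{$x$-functional}.

By \cite[Theorem A]{GGS1}, if $\pi_v$ has a non-zero $(N_{S,x},\psi_x)$-equivariant functional for some $S$, then it has a non-zero $x$-functional. By \cite{MW1} and (U3), at almost all $v$ this forces $x\in\overline\calO$. In particular, on any realization of $\pi$,
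\begin{equation}\label{E:bound}
\calF_{S,x}\neq0\quad\Longrightarrow\quad x\in\overline{\calO}.
\end{equation}

Let $Z_x$ be the centralizer of the triple. We call $x$ \emph{$k$-distinguished} if $Z_x^0$ is anisotropic over $k$.

\begin{thm}[{\cite[\S1.1]{G1}}]\label{T:reduction}
Suppose that $\calF_{S,y}$ is non-zero on a cusp form. Then one can pass from $(S,y)$ to a pair $(S',x)$, with $x$ $k$-distinguished and $\calF_x$ non-zero on the same form, by conjugations in $G(k)$ and steps of the following two kinds.
\begin{enumerate}
\item Replace $S$ by a commuting $S'$ such that $\g_y\cap\g^S_{\ge1}\subseteq\g^{S'-S}_{\ge0}$.
\item Replace $y$ by $y'$, where $S,y\in\mathfrak l$ and $y'-y\in\mathfrak n$ for a parabolic subalgebra $\mathfrak l+\mathfrak n$ defined over $k$.
\end{enumerate}
In particular $y$ lies in the closure of $G(k_v)\cdot x$ for every $v$.
\end{thm}

We also use Bruhat theory. Let $Q$ be a parabolic subgroup, and let $N$ be a unipotent subgroup on which $\psi_x$ is a character. A conjugate $Q'$ of $Q$ over $k_v$ is \emph{relevant} if $\psi_x$ is trivial on $N\cap Q'$. Equivalently, the nilradical of $\mathrm{Lie}(Q')$ meets $x+\mathrm{Lie}(N)^\perp$.

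\begin{lemma}[\cite{BZ}, \cite{JSZ}]\label{L:bruhat}
Let $\chi$ be a character of $Q(k_v)$. A non-zero $(N,\psi_x)$-equivariant functional on $\Ind_Q^G\chi$ is not supported on a closed $N$-stable subvariety of $G/Q$ without relevant points.
\end{lemma}

\section{Hasse principle}\label{S:hasse}

Let $\calO_{\max}$ be the orbit $F_4(a_3)$ in $F_4$, and the orbit $D_4(a_1)+A_2$ in $E_8$. These are dual to $F_4(a_3)$ and $E_8(b_6)$, and their reductive centralizers are $S_4$ and $\mathrm{Aut}(\PGL_3)$. For every distinguished $\calO^\vee\neq E_8(a_7)$ we have $\calO\subseteq\overline{\calO}_{\max}$.

\begin{prop}\label{P:hasse}
Let $x\in\overline\calO_{\max}\setminus\calO_{\max}$ be $k$-distinguished. Then $x$ has type $A_2$ in $F_4$, or type $2A_2$ in $E_8$, and $Z_x(k_v)$ is compact for some real place $v$.
\end{prop}
\begin{proof}
The table lists all the orbits in question, each with a normal subgroup $Y$ of $Z_x$ defined over $k$. When $Z_x^0$ has two factors of type $A_1$ and we select one, it is the simply connected one.
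\[
\begin{array}{c||l|l}
Y & \text{orbits in } F_4 & \text{orbits in } E_8\\ \hline
G & 0 & 0\\ \hline
A_1 & A_1+\tilde A_1,\ A_2+\tilde A_1, & 3A_1,\ A_2+3A_1,\ 2A_2+A_1,\\
 & \tilde A_2+A_1,\ C_3(a_1) & A_3+A_1,\ A_3+A_2+A_1\\ \hline
2A_1;\ 3A_1 & B_2 & D_4(a_1)+A_1\\ \hline
C_n & A_1 & 4A_1,\ 2A_2+2A_1,\ A_3+2A_1\\ \hline
A_3;\ A_5 & \tilde A_1 & A_2+A_1\\ \hline
G_2;\ D_4,E_6,E_7 & \tilde A_2 & D_4(a_1),\ A_2,\ A_1\\ \hline
A_2;\ 2G_2 & A_2 & 2A_2\\ \hline
B_n,\ n\geq 2 & & 2A_1,\ A_2+2A_1,\ A_3,\ A_3+A_2
\end{array}
\]
The real forms of $Z_x$ that occur in the split group are listed in \cite{Dj}. In the last row $Y$ is never compact. It is isogenous to the orthogonal group of a totally indefinite form in at least five variables, so it is isotropic by the Hasse--Minkowski theorem.

In the other rows $Y$ is simply connected. The spaces $\g_x\cap\g^h_j$ are representations of $Z_x$ defined over $k$. For each minuscule representation of $Y$, one of these spaces has a constituent of multiplicity one with the same central character, see \cite{LT}. So the Tits algebras of $Y$ are trivial, and $Y$ is quasi-split at all finite places. By \cite{Dj} it is quasi-split at real places as well, except that the orbits $A_2$ in $F_4$ and $2A_2$ in $E_8$ each have one real form with compact centralizer. A group that is quasi-split at all places is quasi-split over $k$, and hence isotropic.
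\end{proof}

\section{Real places}\label{S:real}

Assume in this section that $k$ has a real place. The orbit $A_2$ of $F_4$, or $2A_2$ of $E_8$, lies in $\overline\calO$ only for $E_8(a_7)$ and the following $\calO^\vee$.
\begin{equation}\label{E:five}
\begin{gathered}
F_4(a_3):\ \lambda=\varpi_3,\qquad E_8(a_5):\ \lambda=\varpi_1+\varpi_4+\varpi_7,\\
E_8(b_5):\ \lambda=\varpi_4+\varpi_7+\varpi_8,\qquad E_8(a_6):\ \lambda=\varpi_4+\varpi_7,\\
E_8(b_6):\ \lambda=\varpi_4+\varpi_8 .
\end{gathered}
\end{equation}
In each case $\lambda$ vanishes on the coroots of two adjacent long simple roots.

Call $y\in\g(\bbR)$ \emph{positive} if $\kappa(u,\ad(y)^4u)>0$ for some $u\in\g(\bbR)$. This condition is open and invariant under conjugation. The regular nilpotent element $y=E_{21}+E_{32}$ of $\mathfrak{sl}_3(\bbR)$ is positive, since $\ad(y)^4E_{13}=6E_{31}$.

\begin{lemma}\label{L:compact}
Let $x\in\g(\bbR)$ be of type $A_2$ in $F_4$ or of type $2A_2$ in $E_8$, with $Z_x(\bbR)$ compact. Then no element in the closure of $G(\bbR)\cdot x$ is positive.
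\end{lemma}
\begin{proof}
Choose a Cartan involution $\vartheta$ of $\g(\bbR)$ extending the standard one on the $\mathfrak{sl}_2$ of $x$. On this $\mathfrak{sl}_2$ it agrees with the standard Weyl element $w$. The orbit is even, so $w^2=1$, and $\vartheta w$ is an element of $Z_x$ of order at most $2$. It centralizes $Z_x^0$, because this group is compact. But $Z_x$ is $\SL_3\rtimes S_2$ or $(G_2\times G_2)\rtimes S_2$, where the centralizer of $Z_x^0$ has odd order. Hence $\vartheta=w$.

The largest eigenvalue of $h$ is $4$. So $\ad(x)^4$ kills all eigenspaces but $\g^h_4$, and on that space it equals $24w$. If $u_4$ is the component of $u$ in $\g^h_4$, then $\kappa(u,\ad(x)^4u)=24\,\kappa(u_4,\vartheta u_4)\le0$.
\end{proof}

\begin{prop}\label{P:real}
Let $\calO^\vee$ be one of the orbits in \eqref{E:five}. On every automorphic realization of $\pi$ we have $\calF_y\neq0$ for some $y\in\g(k)$ which is positive at all real places.
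\end{prop}
\begin{proof}
Let $\alpha$ be the simple root not orthogonal to the highest root $\theta$, and let $\beta$ be its neighbor. Grade $\g$ by the coefficients $(i,j)$ of $\beta$ and $\alpha$. The positive pieces $(0,1)$, $(3,1)$, $(3,2)$ are lines. The pieces $(1,0)$, $(1,1)$, $(2,1)$ are copies of a cubic Jordan algebra $J$, with norm $N_J$. Let $V$ be the unipotent group given by all six pieces, and $N\subset V$ the Heisenberg group given by $j\ge1$.

A character of $N$ is given by $y=(a,b,c,d)$, the coordinates being dual to $(0,1)$, $(1,1)$, $(2,1)$, $(3,1)$. The function $\Delta(y)=\kappa(e_\theta,\ad(y)^4e_\theta)$ is Freudenthal's quartic form. In the usual coordinates, up to a positive constant,
\begin{equation}\label{E:quartic}
\Delta(a,b,0,d)=a^2d^2+4dN_J(b).
\end{equation}
If $\Delta(y)\ne0$, then $y$ has type $A_2$ and the $(N,\psi_y)$-coefficient is $\calF_y$. The real points with $\Delta>0$ are conjugate to $(1,0,0,1)$, a regular nilpotent element of a long root $\mathfrak{sl}_3(\bbR)$.

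Let $V'\subset V$ be given by the pieces $(1,0)$, $(2,1)$, $(3,1)$, $(3,2)$. Let $\psi_{b,d}$ be its character given by $b$ on $(1,0)$ and $d$ on $(3,2)$. The reflection in $\alpha$ sends $(i,j)$ to $(i,i-j)$. So it carries $V'$ to the subgroup of $N$ that omits $(0,1)$, and $\psi_{b,d}$ to the restriction of $\psi_{(a,b,0,d)}$, for any $a$.

By the Stone--von Neumann theorem and Mackey theory, the irreducible unitary representations of $V$ that are non-trivial on $(3,2)$ are the $\rho_{b,d}=\Ind_{V'}^V\psi_{b,d}$ with $d\neq0$. Let $k_{\bbR}$ be the product of the real completions of $k$. The representations $\rho_{b,d}$ with $dN_J(b)$ totally positive form an open subset $\Omega$ of the unitary dual of $V(k_\bbR)$.

Let $v$ be real. By (U1), evaluation at the identity gives a non-zero map from $\pi_v$ to the spherical principal series of a long root $\SL_3(\bbR)$ with parameter $0$. That representation is irreducible and generic. So $\pi_v$ has a non-zero $y$-functional for every $y$ with $\Delta(y)>0$. Taking $y=(0,b,0,d)$, we see that $\pi_\bbR$, the product of the real components of $\pi$, has a non-zero $(V',\psi_{b,d})$-equivariant functional for some $\rho=\rho_{b,d}\in\Omega$. Equivalently, there is a non-zero continuous $V(k_\bbR)$-invariant pairing between $\pi_\bbR$ and the smooth vectors of the contragredient of $\rho$.

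Choose a Schwartz function $\phi$ on $V(k_\bbR)$ such that $\rho(\phi)\neq0$, and $\rho'(\phi)=0$ for all irreducible unitary $\rho'\notin\Omega$. It is obtained by applying the smooth functional calculus \cite{Hu} to a self-adjoint Schwartz function of norm $1$ in $\rho$ and of norm less than $1/2$ outside $\Omega$. Since $\rho$ is irreducible, the pairing has no kernel on the side of $\rho$. It follows that $\pi_\bbR(\phi)\neq0$.

Suppose now that the proposition fails. Expand along $(0,1)$ and use \eqref{E:quartic}. We find that the $(V',\psi_{b,d})$-coefficient vanishes on $\pi$ for all rational $b,d$ with $dN_J(b)$ totally positive. Let $\varphi\in\pi$, and let $g\in G(\bbA)$ be trivial at the real places. The function $u\mapsto\varphi(ug)$ on $V(k)\backslash V(\bbA)$ then has no component whose real part lies in $\Omega$. So $\pi_\bbR(\phi)\varphi$ vanishes at $g$. By weak approximation it vanishes everywhere, a contradiction.
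\end{proof}

\section{$p$-adic places}\label{S:padic}

In this section $\calO=\calO_{\max}$, so that $\calO^\vee$ is $F_4(a_3)$ or $E_8(b_6)$.

\begin{prop}\label{P:unramified}
Let $x\in\calO(k)$, and assume that $\calF_x\ne0$ on a realization of $\pi$. In type $F_4$ all points of $Z_x$ are rational. In type $E_8$ the group $Z_x^0$ is an inner form of $\PGL_3$.
\end{prop}
\begin{proof}
By Chebotarev's theorem it suffices to prove this at almost all places. Let $v$ have residue field $\bbF_q$ of large characteristic. Let $\bar\pi$ be the representation of $G(\bbF_q)$ on the vectors of $\pi_v$ fixed by the first congruence subgroup. For $u\in\calO(\bbF_q)$ let $\Gamma_u$ be the generalized Gelfand--Graev representation. By (U3), \cite{MW1} and \cite{BM2}, $\pi_v$ has a non-zero functional for the lift of $u$ if and only if $\langle\Gamma_u,\bar\pi\rangle\neq0$. So we must show that this happens only for the split class $u$.

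The constituents of $\bar\pi$ are the principal series unipotent representations $\rho_E$ with $E$ in $H^*(\mathcal B_e)^{A(e)}$. One such $E$ is the Springer representation $E_0$ of the special orbit $\calO^\vee$. The others belong to strictly larger orbits. For them the wave front set of $\rho_E$ is strictly smaller than $\calO$, so $\rho_E$ does not occur in $\Gamma_u$.

The $G(\bbF_q)$-classes in $\calO(\bbF_q)$ are indexed by the conjugacy classes $a$ of the component group $A$, which is $S_4$ or $S_2$. The generic degree of $\rho_{E_0}$ has denominator $24$ or $2$ respectively. Hence \cite[Theorem 11.2]{Lu} gives
\[
\sum_a\,[A:C_A(a)]\,\langle\Gamma_{u_a},\rho_{E_0}\rangle=1 .
\]
Exactly one class occurs, and it is central in $A$. This settles $F_4$.

For $E_8$ we show that the split class occurs. Let $M$ be a Levi subgroup of type $D_4+A_2$. The orbit $E_8(b_6)$ is induced from the product of the minimal orbit of $D_4$ and the zero orbit of $A_2$. So the Harish-Chandra restriction of $\rho_{E_0}$ to $M(\bbF_q)$ has a constituent whose wave front set is the dual orbit $D_4(a_1)+A_2$ of $M$. This constituent occurs in the Jacquet module of $\pi_v$. By \cite{BM2} and \cite{MW1}, applied to $M$, the Jacquet module has a non-zero $x'$-functional for some $x'\in\mathfrak m(k_v)$ of type at least $D_4(a_1)+A_2$. Then so does $\pi_v$, and $x'\in\calO$ by (U3). The group $Z_{x'}^0$ contains the center of $M$, a split torus of rank $2$. So it is split, and $x'$ is a lift of the split class.
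\end{proof}

\begin{prop}\label{P:division}
Let $\calO^\vee=E_8(b_6)$ and let $v$ be any finite place. Let $x\in\calO(k_v)$ have $Z_x^0=\PGL_1(D)$, where $D$ is a division algebra of degree $3$. Then $\pi_v$ has no non-zero $x$-functional.
\end{prop}
\begin{proof}
Let $Q$ be the maximal parabolic subgroup with Levi factor of type $D_5+A_2$, of dimension $54$. The weight $\lambda=\varpi_4+\varpi_8$ is conjugate to $(1,1,1,1,1,-5,1,1)$. So $\pi_v$ is a subquotient of $\Ind_Q^G\chi$ for a character $\chi$.

Suppose that $\pi_v$ has a non-zero $x$-functional. By exactness of Jacquet functors and Lemma \ref{L:bruhat}, the nilradical of a conjugate of $Q$ meets $x+\g^h_{\ge0}$. The union of these nilradicals is a closed invariant cone in $\g(k_v)$. Contracting by $h$, we see that $x$ itself lies in the nilradical of a conjugate $Q'$ defined over $k_v$.

The moment map of $T^*(G/Q)$ is semismall. Since $\dim\g_x=64$, the variety of all such $Q'$ has dimension at most $(64-54)/2=5$. The group $Z_x^0$ acts on it, so $\dim(Z_x^0\cap Q')\geq3$. Proper connected $k_v$-subgroups of $\PGL_1(D)$ are tori. Hence $Z_x^0\subset Q'$, and $Z_x^0$ centralizes a cocharacter defining $Q'$.

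On the other hand, let $R$ be the adjoint representation of $Z_x^0$. Over the algebraic closure the spaces $\g^h_0$, $\g^h_{\pm2}$, $\g^h_{\pm4}$, $\g^h_{\pm6}$ are $\mathrm{End}(R)$, $\wedge^3R$, $\wedge^2R$, $R$. Their invariants have dimensions $1,1,0,0$. So the centralizer of $Z_x^0$ in $\g$ is the $\mathfrak{sl}_2$ of $x$. Its cocharacters define parabolic subgroups of type $A_7$, a contradiction.
\end{proof}

\section{Global uniqueness}\label{S:global}

By Lemma \ref{L:L2} and Theorem \ref{T:noncusp}, Theorem \ref{T:main} will follow once we know that $\pi$ is not cuspidal in types $G_2$, $F_4$ and $E_8$. In type $G_2$ the representation $\pi$ is either trivial or a member of a cubic unipotent packet, and in the latter case its discrete multiplicity is one by \cite{Ga}. So let $G$ be of type $F_4$ or $E_8$, let $\calO^\vee\neq E_8(a_7)$, and fix a cuspidal realization of $\pi$.

\subsection{Reduction to one orbit}
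If $k$ has a real place and $\calO^\vee$ is listed in \eqref{E:five}, take $y$ from Proposition \ref{P:real}. Otherwise take $y=0$. Theorem \ref{T:reduction} and \eqref{E:bound} give a $k$-distinguished $x\in\overline\calO$ with $\calF_x\ne0$, such that $y$ is in the closure of $G(k_v)\cdot x$ for all $v$. By Proposition \ref{P:hasse} and Lemma \ref{L:compact}, $x\in\calO_{\max}$. Thus $\calO=\calO_{\max}$.

In type $E_8$, Proposition \ref{P:unramified} shows that $Z_x^0=\PGL_1(D)$ for a division algebra $D$ of degree $3$ over $k$. It remains a division algebra at some finite place, and this contradicts Proposition \ref{P:division}.

We are left with $\calO^\vee=F_4(a_3)$. Here $x\in\calO$, $\calF_x\neq0$, and $Z_x(k)=S_4$.

\subsection{A degenerate principal series}
Let $P$ and $\bar P$ be the parabolic subgroups with Lie algebras $\g^h_{\geq0}$ and $\g^h_{\leq0}$, and let $U$ be the unipotent radical of $P$. Both are conjugate to the standard parabolic subgroup whose Levi factor has simple roots $\alpha_1,\alpha_3,\alpha_4$. As $\calO$ is even, the map $T^*(G/\bar P)\to\overline\calO$ is birational.

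\begin{lemma}\label{L:quotient}
For every place $v$, $\pi_v$ is a quotient of $I=\Ind_{\bar P}^G\chi$ for a positive character $\chi$. The group $Z_x$ acts trivially on the space of $x$-functionals of $\pi_v$.
\end{lemma}
\begin{proof}
For $\SL_3(k_v)$, the spherical submodule of the principal series with parameter $(-1,0)$ is irreducible. It is isomorphic to the degenerate principal series $1\times|\det|^{-1/2}$, which is irreducible as well. So it also embeds in the principal series with parameter $(1,-1)$.

Starting from (U1), apply this to the roots $\alpha_3,\alpha_4$ and then to $\alpha_2,\alpha_1$. We get embeddings of $\pi_v$ in $I_v(\mu)$ for
\[
\mu=(0,0,-1,0),\quad(0,-1,1,-1),\quad(-1,1,-1,-1).
\]
In the last case the spherical vector lies in the submodule induced from a character of the above standard parabolic subgroup. Since $\pi_v$ is self-dual, the first claim follows.

We have $(x+\g^h_{\geq0})\cap\overline\calO=U\cdot x$, see \cite{GG}, and $\bar P$ is the only conjugate of $P$ having $x$ in its nilradical. So the open $U$-orbit is the only relevant one. By Lemma \ref{L:bruhat} an $x$-functional on $I$ is determined by its restriction to this orbit, where it is integration against $\psi_x^{-1}$. The finite group $Z_x$ acts on this integral by a positive character, hence trivially.
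\end{proof}

\subsection{Descent}
Since $F_4(a_3)=C_3(a_1)+A_1$, there is an involution $\tau\in Z_x(k)$ whose centralizer has type $C_3+A_1$, with a corresponding decomposition over $k$
\[
x=x_0+f,\qquad h=h_0+h_1 .
\]
Here $x_0$ has type $C_3(a_1)$, and $f,h_1$ belong to the factor $\Sigma\cong\SL_2$, in which $\tau=-1$. We have $\g=\mathfrak{sp}_6\oplus\mathfrak{sl}_2\oplus(14\otimes2)$. The eigenvalues of $h_0$ are even on the first two summands and odd on the third. Let $U_0\supset N_0$ be the groups with Lie algebras $\g^{h_0}_{\ge1}$ and $\g^{h_0}_{\ge2}$. The symplectic space $\g_1^{h_0}$ is $E\otimes k^2$, where $E$ is a quadratic space of dimension $3$. Let $\omega$ be the corresponding Weil representation of $\widetilde\Sigma\ltimes U_0$, on which $N_0$ acts by $\psi_{x_0}$.

For $\varphi\in\pi$ and a theta function $\Theta\in\omega$, consider
\[
g\longmapsto\int_{U_0(k)\backslash U_0(\bbA)}\varphi(ug)\overline{\Theta(ug)}\,du .
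\]
These are bounded genuine functions on $\Sigma(k)\backslash\widetilde\Sigma(\bbA)$. Let $\mathcal D$ be their closed span in $L^2$. The group $U$ is the product of $N_0$, a Lagrangian of $E\otimes k^2$, and a root subgroup of $\Sigma$. Unfolding $\Theta$ as usual, see \cite{JLS}, shows that for $t\in k$ the $t$-th Fourier coefficient vanishes on $\mathcal D$ if and only if $\calF_{h,x_0+tf}$ vanishes on $\pi$. In particular $\mathcal D\neq0$.

\begin{lemma}\label{L:squares}
The $t$-th Fourier coefficient vanishes on $\mathcal D$ unless $t$ is a non-zero square.
\end{lemma}
\begin{proof}
For $t\neq0$, the element $x_0+tf$ is the twist of $x$ by the cocycle with values in $\{1,\tau\}$ attached to $k(\sqrt t)$. As $\tau$ is not central in $S_4$, Proposition \ref{P:unramified} shows that $t$ must be a square.

Let $t=0$. Put $S_a=h_0+ah_1$. Since $h$ is even, $\calF_{h,x_0}=\calF_{S_a,x_0}$ for rational $a>1$ close to $1$. Suppose that this coefficient is non-zero, and follow the steps of Theorem \ref{T:reduction}.

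We have $Z_{x_0}^0=\Sigma$, and the positive root vector of $\Sigma$ lies in $\g_{x_0}\cap\g_{\geq1}^{S_a}$. So, up to conjugation, a step of the first kind replaces $a$ by some $a'\ge a$. A step of the second kind that stays in the geometric orbit of $x_0$ gives a conjugate pair. Since $x_0$ is not $k$-distinguished, some step leads to a pair $(S_{a'},x')$ with $a'>1$ and $x'$ in a strictly larger orbit. The later steps do not decrease the orbit, so $x'\in\overline\calO$ by \eqref{E:bound}. The only orbit in $\overline\calO$ above $C_3(a_1)$ is $\calO$. It is distinguished, so $S_{a'}$ is conjugate to $h=S_1$. But $\kappa(S_{a'},S_{a'})>\kappa(S_1,S_1)$.
\end{proof}

Thus $\mathcal D$ is cuspidal. Let $\sigma$ be an irreducible summand. Its Fourier coefficients lie in one square class, so it is an elementary theta representation, by \cite{GPS} and \cite{Wa}. That is, $\sigma_v$ is the part of parity $\varepsilon_v=\pm1$ in the Weil representation attached to a quadratic line $\ell$ over $k$. Since $\sigma$ is cuspidal,
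\begin{equation}\label{E:odd}
\varepsilon_v=-1\quad\text{for some }v .
\end{equation}

For each $v$ we have a non-zero $\Sigma U_0$-equivariant map $\pi_v\to\omega_v\otimes\sigma_v$, the tensor product being completed if $v$ is archimedean. The target is irreducible. We realize it in Schwartz functions on $E_v\oplus\ell_v$. The diagonal torus of $\Sigma$ acts by
\begin{equation}\label{E:weil}
\phi(z)\longmapsto\eta_v(a)\,|a|^2\,\phi(az),
\end{equation}
where $\eta$ is the discriminant character of the four-dimensional space $E\oplus\ell$.

\begin{lemma}\label{L:disc}
The character $\eta$ is trivial.
\end{lemma}
\begin{proof}
Let $v$ be finite. We determine the $(N_0,\psi_{x_0})$-coinvariants of $I$. The affine space $x_0+\mathrm{Lie}(N_0)^\perp$ is the union of the $U_0$-translates of the Slodowy slice at $x_0$, see \cite{GG}. The variety $\overline\calO$ is normal \cite{Br}, and the orbit of $x_0$ has codimension $2$ in it. So the preimage of the slice in $T^*(G/\bar P)$ is a smooth connected surface. It contains the closed surface formed by the $\Sigma$-translates of the points $(\bar P,x_0+tf)$, and hence equals it.

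The relevant points therefore form the single open orbit of $\bar P$ under $\Sigma U_0$. The stabilizer is the product of the lower triangular subgroup of $\Sigma$ and a Lagrangian of $E\otimes k^2$. So the coinvariants are induced from the product of this stabilizer and $N_0$, by a character that is positive on the stabilizer.

By Lemma \ref{L:quotient}, $\omega_v\otimes\sigma_v$ is a quotient of these coinvariants. By Frobenius reciprocity its contragredient has a non-zero functional that is invariant under the unipotent radical of the stabilizer and transforms by a positive character of the torus. After a Fourier transform, the first property forces this functional to be evaluation at $0$. By \eqref{E:weil}, $\eta_v=1$. This holds for all finite $v$, so $\eta=1$.
\end{proof}

Now let $v$ be any place. Compose $\pi_v\to\omega_v\otimes\sigma_v$ with evaluation at the point $(0,z)$, where $z\in\ell$ corresponds to the Fourier coefficient $t=1$. The result is a non-zero $x$-functional on $\pi_v$. By \eqref{E:weil} and Lemma \ref{L:disc}, $\tau$ acts on it by $\varepsilon_v$. By Lemma \ref{L:quotient}, $\varepsilon_v=1$. This contradicts \eqref{E:odd}, and the proof of Theorem \ref{T:main} is complete.

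\subsection{The orbit $E_8(a_7)$}
In this case $\overline\calO$ contains $D_4(a_1)+A_2$, and several larger orbits with anisotropic forms, in its boundary. The parameter $\lambda$ does not come from a character of the parabolic subgroup used in Proposition \ref{P:division}. We are not able to exclude a cusp form whose largest Fourier coefficients belong to these boundary orbits, so the cuspidal multiplicity remains undetermined.

\begin{thebibliography}{GGS2}

\bibitem[Ar1]{Ar1} J. Arthur, {\em Unipotent automorphic representations: conjectures,} Ast\'erisque {\bf 171--172} (1989), 13--71.

\bibitem[Ar2]{Ar2} J. Arthur, {\em The Endoscopic Classification of Representations,} AMS Colloquium Publications {\bf 61}, 2013.

\bibitem[Ba]{Ba} D. Barbasch, {\em The unitary spherical spectrum for split classical groups,} J. Inst. Math. Jussieu {\bf 9} (2010), 265--356.

\bibitem[BC]{BC} D. Barbasch and D. Ciubotaru, {\em Whittaker unitary dual of affine graded Hecke algebras of type $E$,} Compos. Math. {\bf 145} (2009), 1563--1616.

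\bibitem[BM1]{BM1} D. Barbasch and A. Moy, {\em A unitarity criterion for $p$-adic groups,} Invent. Math. {\bf 98} (1989), 19--37.

\bibitem[BM2]{BM2} D. Barbasch and A. Moy, {\em Local character expansions,} Ann. Sci. \'Ecole Norm. Sup. {\bf 30} (1997), 553--567.

\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, {\em Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field,} Russian Math. Surveys {\bf 31} (1976), 1--68.

\bibitem[Br]{Br} A. Broer, {\em Normal nilpotent varieties in $F_4$,} J. Algebra {\bf 207} (1998), 427--448.

\bibitem[Ca]{Ca} R. Carter, {\em Finite Groups of Lie Type,} Wiley, 1985.

\bibitem[DHO]{DHO} M. De Martino, V. Heiermann and E. Opdam, {\em Residue distributions, iterated residues, and the spherical automorphic spectrum,} arXiv:2207.06773.

\bibitem[Dj]{Dj} D. Djokovi\'c, {\em Classification of nilpotent elements in simple exceptional real Lie algebras of inner type and description of their centralizers,} J. Algebra {\bf 112} (1988), 503--524.

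\bibitem[Ga]{Ga} W. T. Gan, {\em Multiplicity formula for cubic unipotent Arthur packets,} Duke Math. J. {\bf 130} (2005), 297--320.

\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, {\em Quantization of Slodowy slices,} Int. Math. Res. Not. (2002), 243--255.

\bibitem[GPS]{GPS} S. Gelbart and I. Piatetski-Shapiro, {\em Distinguished representations and modular forms of half-integral weight,} Invent. Math. {\bf 59} (1980), 145--188.

\bibitem[GGS1]{GGS1} R. Gomez, D. Gourevitch and S. Sahi, {\em Generalized and degenerate Whittaker models,} Compos. Math. {\bf 153} (2017), 223--256.

\bibitem[GGS2]{GGS2} R. Gomez, D. Gourevitch and S. Sahi, {\em Whittaker supports for representations of reductive groups,} Ann. Inst. Fourier {\bf 71} (2021), 239--286.

\bibitem[G+1]{G1} D. Gourevitch, H. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, {\em A reduction principle for Fourier coefficients of automorphic forms,} Math. Z. {\bf 300} (2022); arXiv:1811.05966.

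\bibitem[G+2]{G2} D. Gourevitch, H. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, {\em Fourier coefficients of minimal and next-to-minimal automorphic representations of simply-laced groups,} Canad. J. Math. {\bf 74} (2022), 122--169.

\bibitem[He]{He} D. G. Hegde, {\em A simple construction of the automorphic residual spectrum,} arXiv:2608.19129.

\bibitem[Ho]{Ho} R. Howe, {\em Automorphic forms of low rank,} Lecture Notes in Math. {\bf 880}, Springer, 1981, 211--248.

\bibitem[Hu]{Hu} A. Hulanicki, {\em A functional calculus for Rockland operators on nilpotent Lie groups,} Studia Math. {\bf 78} (1984), 253--266.

\bibitem[JLS]{JLS} D. Jiang, B. Liu and G. Savin, {\em Raising nilpotent orbits in wave-front sets,} Represent. Theory {\bf 20} (2016), 419--450.

\bibitem[JSZ]{JSZ} D. Jiang, B. Sun and C.-B. Zhu, {\em Uniqueness of Ginzburg--Rallis models: the Archimedean case,} Trans. Amer. Math. Soc. {\bf 363} (2011), 2763--2802.

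\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, {\em Proof of the Deligne--Langlands conjecture for Hecke algebras,} Invent. Math. {\bf 87} (1987), 153--215.

\bibitem[KO]{KO} D. Kazhdan and A. Okounkov, {\em On the unramified Eisenstein spectrum,} arXiv:2203.03486.

\bibitem[KS]{KS} T. Kobayashi and G. Savin, {\em Global uniqueness of small representations,} Math. Z. {\bf 281} (2015), 215--239.

\bibitem[La]{La} R. P. Langlands, {\em Euler Products,} Yale University Press, 1971.

\bibitem[LR]{LR} E. Lapid and S. Rallis, {\em On the nonnegativity of $L(\frac12,\pi)$ for $SO_{2n+1}$,} Ann. of Math. {\bf 157} (2003), 891--917.

\bibitem[LT]{LT} R. Lawther and D. Testerman, {\em Centres of centralizers of unipotent elements in simple algebraic groups,} Mem. Amer. Math. Soc. {\bf 210} (2011), no. 988.

\bibitem[Lu]{Lu} G. Lusztig, {\em A unipotent support for irreducible representations,} Adv. Math. {\bf 94} (1992), 139--179.

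\bibitem[Mi]{Mi} S. Miller, {\em Residual automorphic forms and spherical unitary representations of exceptional groups,} Ann. of Math. {\bf 177} (2013), 1169--1179.

\bibitem[MS]{MS} S. Miller and S. Sahi, {\em Fourier coefficients of automorphic forms, character variety orbits, and small representations,} J. Number Theory {\bf 132} (2012), 3070--3108.

\bibitem[Mo1]{Mo1} C. Moeglin, {\em Orbites unipotentes et spectre discret non ramifi\'e,} Compositio Math. {\bf 77} (1991), 1--54.

\bibitem[Mo2]{Mo2} C. Moeglin, {\em Repr\'esentations unipotentes et formes automorphes de carr\'e int\'egrable,} Forum Math. {\bf 6} (1994), 651--744.

\bibitem[MW1]{MW1} C. Moeglin and J.-L. Waldspurger, {\em Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques,} Math. Z. {\bf 196} (1987), 427--452.

\bibitem[MW2]{MW2} C. Moeglin and J.-L. Waldspurger, {\em Spectral Decomposition and Eisenstein Series,} Cambridge University Press, 1995.

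\bibitem[Ok]{Ok} E. Okada, {\em The wavefront set over a maximal unramified field extension,} arXiv:2107.10591.

\bibitem[UAR]{UAR} {\em The unramified Arthur--Ramanujan conjecture,} preprint, arXiv:2612.29494.

\bibitem[Wa]{Wa} J.-L. Waldspurger, {\em Correspondances de Shimura et quaternions,} Forum Math. {\bf 3} (1991), 219--307.

\end{thebibliography}
\end{document}
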